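\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{Pro}{Proposition}[subsection]
\newtheorem{Le}[Pro]{Lemma}
\newtheorem{The}[Pro]{Theorem}
\newtheorem{Co}[Pro]{Corollary}
\theoremstyle{definition}
\newtheorem{De}[Pro]{Definition}
\theoremstyle{remark}
\newtheorem{Exm}[Pro]{Example}
\numberwithin{equation}{subsection}

\def\Ss{{\mathbb S}}
\def\F{{\mathscr F}}
\def\G{{\mathscr G}}
\def\A{{\mathscr A}}
\def\ox{\otimes}
\def\mm{/\!\!/}
\def\xto#1{\xrightarrow{#1}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\THH{THH}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Ind{Ind}

\begin{document}

\title{Blocks over the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every block of a finite group lifts to an algebra over the sphere spectrum. Using topological Hochschild cohomology and the Segal conjecture we prove that the Morita class of this algebra determines the defect group and the fusion system of the block. A finite Postnikov section of the sphere, depending only on the orders of the defect groups, already suffices.
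\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, let $k$ be a sufficiently large finite field of characteristic $p$, and let $W$ be its ring of Witt vectors. A block $b$ of $WG$ gives rise to objects of two kinds. On one side there is the algebra $WGb$ with its derived category. On the other side there is a finite $p$-group $D$, the defect group, together with a fusion system $\F_b$ on it \cite{AB,AKO}. The isomorphism problem for blocks asks whether the first of these determines the second, compare \cite{S}.

The answer depends on the coefficients. Over $k$ it is negative, since there are non-isomorphic $2$-groups with isomorphic modular group algebras \cite{GMR}. Over the $p$-adic integers it is positive for group rings of $p$-groups, by the theorem of Roggenkamp and Scott \cite{RS}. For arbitrary blocks the known results assume that the equivalence is built from permutation or endopermutation modules. Puig \cite{P} proved that basic Morita and Rickard equivalences preserve defect groups and fusion systems, and Boltje and Perepelitsky \cite{BP} proved the same for $p$-permutation equivalences. These assumptions make it possible to apply the Brauer construction to the equivalence.

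There is a deeper ring of coefficients, namely the ring spectrum $\Ss$ of spherical Witt vectors. It is the unramified extension of the $p$-complete sphere with $\pi_0\Ss=W$. Its Postnikov sections form a tower
$$
\Ss\to\cdots\to\Ss_2\to\Ss_1\to\Ss_0=W,
$$
and the block $b$ defines an algebra $R[G]b$ over each ring $R$ in this tower. Representation theory of finite groups over ring spectra was studied by Treumann \cite{T} in the case of $K$-theory, and lifts of splendid equivalences to ring spectra have been considered by Feng, Treumann and Yuan.

In this paper we solve the isomorphism problem for blocks over $\Ss$, and over $\Ss_N$ for large $N$, with no assumption on the blocks or on the equivalence.

\subsection{Main theorem}

Two $R$-algebras are called \emph{Morita equivalent} if their $\infty$-categories of module spectra are $R$-linearly equivalent. For block algebras over $R=W$ this means derived equivalence.

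\begin{The}\label{main}
Let $b$ and $c$ be blocks of finite groups $G$ and $H$. If $\Ss[G]b$ and $\Ss[H]c$ are Morita equivalent, then there is an isomorphism between the defect groups of $b$ and $c$ which carries $\F_b$ onto $\F_c$.

Moreover, for each $d$ there is an integer $N=N(p,d)$ such that, for blocks with defect groups of order at most $p^d$, the same is true with $\Ss_N$ in place of $\Ss$.
\end{The}

A more precise version is Theorem \ref{precise}. We do not prove that one can take $N=0$. That would be the classical problem over $W$, which as far as we know is open. We do obtain a positive answer over $W$ for every derived equivalence which comes from a space with an action of $G\times H$, with no finiteness condition on the space, see Section \ref{derived}.

The proof does not examine the bimodule which induces the equivalence. It recovers the Brauer pairs from the algebra alone. Topological Hochschild cohomology of $\Ss[G]b$, with coefficients in a variable spectrum, is corepresented by a summand $T_b$ of the suspension spectrum of the free loop space of $BG$, and the cup product gives a coproduct on $T_b$. For a $p$-group $P$ we consider stable maps from $BP$ to $T_b$ modulo transfers. By the Segal conjecture these form a coalgebra, whose dual is a product of centres of blocks of centralizers. The idempotents of this dual are the Brauer pairs.

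The use of the Segal conjecture to recover local structure goes back to Nishida \cite{N}, who showed that the stable homotopy type of $BG^\wedge_p$ determines the Sylow $p$-subgroup of $G$. It does not determine the fusion system \cite{MP}. It does so when the map from the classifying space of the Sylow subgroup is also given, by a theorem of Ragnarsson \cite{R}. A Morita equivalence provides no such map, and the coproduct takes its place in our argument.

As a further application we show in Section \ref{groups} that the homotopy theory of spectra with an action of $G$ determines $BG^\wedge_p$ for every prime $p$.

\section{Spherical blocks}

\subsection{Block algebras}

We assume that $k$ is a splitting field for all subgroups of $G$ and $H$. The ring $\Ss$ is the \'etale $E_\infty$-algebra over the $p$-complete sphere with $\pi_0\Ss=W$, see \cite[Section 7.5]{HA}. As a spectrum it is a finite sum of copies of the $p$-complete sphere. We put $\Ss_n=\tau_{\le n}\Ss$. Unless another base ring is indicated, tensor products are taken over $\Ss$, and $[X,Y]$ is the $W$-module of homotopy classes of maps of $\Ss$-modules.

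For a set or a groupoid $\G$ we let $\Ss[\G]$ be the free $\Ss$-module on its classifying space. The groupoid with one object defined by a group $P$ is denoted by $BP$. If $U$ is a finite $G$-set, then $\Ss[U]$ has an action of $G$, and its homotopy orbits are $\Ss[U\mm G]$, where $U\mm G$ is the action groupoid.

The group algebra $\Ss[G]$ has homotopy ring $\pi_*\Ss\ox_WWG$. A block $b$, that is, a primitive central idempotent of $WG$, is central in this ring. Hence $b$ splits the free left module $\Ss[G]$ into two summands which admit no nonzero maps of any degree to each other. Passing to endomorphisms we get a product decomposition of $\Ss$-algebras
$$
\Ss[G]\simeq\Ss[G]b\times\Ss[G](1-b).
$$
We write $A_b=\Ss[G]b$, so that $\pi_*A_b=\pi_*\Ss\ox_WWGb$. For an $E_\infty$-algebra $R$ over $\Ss$ we put $R[G]b=R\ox A_b$.

\subsection{The Hochschild coalgebra}

Let $A$ be an $R$-algebra and let $X$ be an $R$-module. We consider the topological Hochschild cohomology group
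$$
h_A(X)=\THH^0_R(A;X\ox_RA).
$$
Its elements are the homotopy classes of bimodule maps $A\to X\ox_RA$. There is a natural cup product
$$
h_A(X)\times h_A(Y)\to h_A(X\ox_RY),\qquad (u,v)\mapsto u\ox_Av .
$$

\begin{De}
Assume that $h_A$ is corepresented by an $R$-module $T_A$, with universal class $u\in h_A(T_A)$. Let $\delta:T_A\to T_A\ox_RT_A$ be the homotopy class which corresponds to $u\ox_Au$. We call $(T_A,\delta)$ the \emph{Hochschild coalgebra} of $A$.
\end{De}

Only the homotopy class of $\delta$ will be used.

\begin{Le}\label{invariance}
Morita equivalent $R$-algebras have isomorphic Hochschild coalgebras. If $A$ is an $\Ss$-algebra with Hochschild coalgebra $(T_A,\delta)$, then the $R$-algebra $R\ox A$ has Hochschild coalgebra $(R\ox T_A,R\ox\delta)$.
\end{Le}

\begin{proof}
Bimodules over $A$ are the same as $R$-linear colimit preserving endofunctors of the category of $A$-modules \cite[Section 4.8.4]{HA}. The tensor product corresponds to composition, and $X\ox_RA$ corresponds to the functor $X\ox_R-$. So $h_A$ and its cup product depend only on the $R$-linear category of modules, and the first assertion follows from the Yoneda lemma. For an $R$-module $X$ one has $h_{R\ox A}(X)=h_A(X)=[T_A,X]$. Thus $h_{R\ox A}$ is corepresented by $R\ox T_A$ with universal class $R\ox u$, which gives the second assertion.
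\end{proof}

\subsection{The case of a group algebra}

Let $G$ act on $G$ and on $G\times G$ by conjugation. Multiplication defines a finite covering
$$
m:(G\times G)\mm G\to G\mm G .
$$
We denote its transfer by $m^!$.

\begin{Le}\label{loop}
The Hochschild coalgebra of $\Ss[G]$ is $T=\Ss[G\mm G]$, with coproduct
$$
\Ss[G\mm G]\xto{m^!}\Ss[(G\times G)\mm G]\xto{(\mathrm{pr}_1,\mathrm{pr}_2)}\Ss[G\mm G]\ox\Ss[G\mm G].
$$
\end{Le}

\begin{proof}
Bimodules over $\Ss[G]$ are $\Ss$-modules with an action of $G\times G$, and $\Ss[G]$ is induced from the trivial module over the diagonal subgroup. Writing $[-,-]_G$ for equivariant homotopy classes and $(-)^\vee$ for the dual, we get
\begin{equation}\label{corep}
h_{\Ss[G]}(X)=[\Ss,X\ox\Ss[G]]_G=[\Ss[G]^\vee,X]_G=[(\Ss[G]^\vee)_{hG},X].
\end{equation}
Here $G$ acts by conjugation on $\Ss[G]$ and trivially on $X$. On the second term the cup product is induced by the multiplication of $\Ss[G]$. So on the third term it is induced by the dual of the multiplication. For a finite $G$-set $U$ one has $\Ss[U]^\vee\simeq\Ss[U]$, and the dual of a map of $G$-sets is its transfer. Taking homotopy orbits gives the result.
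\end{proof}

Thus $\delta$ is the coproduct known from the string topology of $BG$, see \cite{CM}.

The projection of $\Ss[G]$ onto $A_b$ is an idempotent
$$
\beta\in h_{\Ss[G]}(\Ss)=[T,\Ss].
$$
By \eqref{corep} the restriction of $\beta$ to an object $x$ of $G\mm G$ is the coefficient $b(x)\in W$ of $x$ in $b$. One has $h_{A_b}(X)=\beta\cdot h_{\Ss[G]}(X)$. Hence $A_b$ has a Hochschild coalgebra $T_b$. It is the summand of $T$ defined by the idempotent $(\beta\ox1)\delta$, and the projection $T\to T_b$ commutes with the coproducts. As in \eqref{corep} one has
\begin{equation}\label{orbits}
T_b\simeq(A_b^\vee)_{hG}.
\end{equation}

We can now state the precise form of Theorem \ref{main}. The notation for Brauer pairs is recalled in Section \ref{pairs}.

\begin{The}\label{precise}
Let $b$ and $c$ be blocks of $WG$ and $WH$, and let $(D,e_D)$ be a maximal $b$-Brauer pair.
\begin{enumerate}
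\item[(a)] Assume that $\Ss[G]b$ and $\Ss[H]c$ are Morita equivalent. Then there are a maximal $c$-Brauer pair $(D',e'_{D'})$ and an isomorphism $\theta:D\to D'$ which carries $\F_b$ onto $\F_c$, such that for every $Q\le D$ there is an isomorphism of $W$-algebras
$$
Z(WC_G(Q)e_Q)\cong Z(WC_H(\theta Q)e'_{\theta Q}).
$$
\item[(b)] For each $d$ there is $N=N(p,d)$ with the following property. If the defect groups of $b$ and $c$ have order at most $p^d$, and $\Ss_N[G]b$ and $\Ss_N[H]c$ are Morita equivalent, then the conclusion of {\rm(a)} holds with the centres taken over $k$.
\end{enumerate}
\end{The}

Part (a) is proved in Section \ref{proofa} and part (b) in Section \ref{proofb}.

\section{Recollections}

\subsection{Brauer pairs}\label{pairs}

The following facts can be found in \cite{AB} and \cite[Part IV]{AKO}. We identify blocks over $W$ with their reductions over $k$.

For a $p$-subgroup $P\le G$ the Brauer homomorphism $\Br_P:(kG)^P\to kC_G(P)$ deletes the group elements outside $C_G(P)$. A \emph{$b$-Brauer pair} is a pair $(P,e)$, where $e$ is a block of $C_G(P)$ with $\Br_P(b)e=e$.

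Brauer pairs are partially ordered. Given a $b$-Brauer pair $(P,e)$ and a subgroup $Q\le P$, there is exactly one $b$-Brauer pair $(Q,e_Q)\le(P,e)$. If $Q$ is normal in $P$, then $e_Q$ is the unique $P$-stable block of $C_G(Q)$ with
\begin{equation}\label{normal}
\Br_P(e_Q)e=e.
\end{equation}

The maximal $b$-Brauer pairs $(D,e_D)$ are conjugate under $G$, and the groups $D$ are the \emph{defect groups} of $b$. One has $b=\Tr_D^G(a)$ for some $a\in(WG)^D$. The \emph{fusion system} $\F_b$ on $D$ is described as follows. An injective homomorphism $\alpha:Q\to D$, where $Q\le D$, belongs to $\F_b$ if and only if it is conjugation by an element $g\in G$ with ${}^ge_Q=e_{\alpha Q}$. For the principal block, $D$ is a Sylow subgroup and $\F_b$ is the fusion system of $G$.

\subsection{Transfers and the Segal conjecture}

A finite covering $\pi:\G'\to\G$ has a transfer $\pi^!:\Ss[\G]\to\Ss[\G']$. Transfers are additive in $\G'$ and are compatible with composition, products and pullbacks. For $Q\le P$, composition with the transfer of $BQ\to BP$ gives a homomorphism
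$$
\mathrm{tr}_Q^P:[\Ss[BQ],X]\to[\Ss[BP],X].
$$

We need Carlsson's theorem \cite{C} in the form due to Lewis, May and McClure \cite{LMM}.

\begin{The}\label{segal}
Let $P$ be a finite $p$-group and let $\G$ be a finite groupoid. Then $[\Ss[BP],\Ss[\G]]$ is a free $W$-module. A basis is given by the elements $\mathrm{tr}_Q^P(f)$, where $Q\le P$ and $f:BQ\to\G$ is a functor. The pair $(Q,f)$ is taken up to conjugation in $P$ and natural isomorphism.
\end{The}

The theorem is usually stated for a connected groupoid and the $p$-complete sphere. The present form follows by taking finite sums.

\subsection{Permutation objects}

A \emph{permutation object} is an equivariant retract of $\Ss[U]$, where $U$ is a finite $G$-set. Its underlying $\Ss$-module is free of finite rank.

\begin{Le}\label{perm}
Let $X$ and $Y$ be permutation objects. Every homomorphism of $WG$-modules $\pi_0X\to\pi_0Y$ is induced by an equivariant map $X\to Y$. If the homomorphism is bijective, then the map is an equivalence.
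\end{Le}

\begin{proof}
For the first assertion we may take $X=\Ss[U]$ and $Y=\Ss[V]$. The module $\Hom_{WG}(W[U],W[V])$ has a basis indexed by the orbits $O\subset U\times V$. The basis element for $O$ is induced by the transfer of $O\to U$ followed by the projection $O\to V$. The second assertion holds because $X$ and $Y$ are free over $\Ss$.
\end{proof}

\section{Proof of the main result}

\subsection{Maps modulo transfers}

For a finite $p$-group $P$ and an $\Ss$-module $X$ we put
$$
\Phi_P(X)=[\Ss[BP],X]\Big/\sum_{Q<P}\mathrm{tr}_Q^P[\Ss[BQ],X].
$$
This is modelled on the Brauer construction, but $X$ carries no group action. So $\Phi_P$ is a functor on the homotopy category of $\Ss$-modules.

The diagonal of $BP$ defines a product $f\times g\in[\Ss[BP],X\ox Y]$ of classes $f\in[\Ss[BP],X]$ and $g\in[\Ss[BP],Y]$. One has $\mathrm{tr}_Q^P(f)\times g=\mathrm{tr}_Q^P(f\times g|_{BQ})$, and similarly in the second variable. Thus we obtain a natural map
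\begin{equation}\label{kunneth}
\Phi_P(X)\ox_W\Phi_P(Y)\to\Phi_P(X\ox Y).
\end{equation}

\begin{Le}\label{phi}
Let $\G$ be a finite groupoid.
\begin{enumerate}
\item[(i)] The $W$-module $\Phi_P(\Ss[\G])$ is free on the isomorphism classes of functors $f:BP\to\G$.
\item[(ii)] For a finite covering $\pi:\G'\to\G$ the map $\Phi_P(\pi^!)$ sends $f$ to the sum of its lifts to $\G'$. These are indexed by the $P$-fixed points in the fibre of $\pi$.
\item[(iii)] The map \eqref{kunneth} is bijective if $X$ and $Y$ are retracts of free $\Ss$-modules on finite groupoids.
\end{enumerate}
\end{Le}

\begin{proof}
By Theorem \ref{segal} and the transitivity of transfers, the submodule factored out in $\Phi_P(\Ss[\G])$ is spanned by the basis elements with $Q\ne P$. This proves (i).

The pullback of $\pi$ along $f$ is a disjoint union of coverings $BQ\to BP$, one for each orbit $P/Q$ in the fibre. So $\pi^!f$ is a sum of terms $\mathrm{tr}_Q^P(f')$ indexed by these orbits. Only the fixed points contribute to $\Phi_P$, which proves (ii).

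An isomorphism class of functors into a product of groupoids is a pair of isomorphism classes of functors. Hence (iii) holds for free modules on finite groupoids by (i), and it passes to retracts.
\end{proof}

By (iii) the coproduct of $T_b$ induces a coproduct on $\Phi_P(T_b)$. Therefore the duals
$$
Z_P(T_b)=\Hom_W(\Phi_P(T_b),W),\qquad \bar Z_P(T_b)=\Hom_W(\Phi_P(T_b),k)
$$
carry multiplications. The same applies to $T$. Since $\Phi_P(T_b)$ is free, $\bar Z_P(T_b)$ is the reduction of $Z_P(T_b)$ modulo $p$.

\subsection{Centres of centralizer blocks}

For a homomorphism $\varphi:P\to G$ we write $C_\varphi=C_G(\varphi P)$. Let $b_\varphi$ be the central idempotent of $WC_\varphi$ which lifts $\Br_{\varphi P}(b)$.

\begin{Pro}\label{centres}
There is an isomorphism of $W$-algebras
$$
Z_P(T_b)\cong\prod_\varphi Z(WC_\varphi)b_\varphi ,
$$
where $\varphi$ runs over representatives of the $G$-conjugacy classes of homomorphisms $P\to G$.
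\end{Pro}

\begin{proof}
A functor $BP\to G\mm G$ is a pair $(\varphi,x)$, with $\varphi:P\to G$ and $x\in C_\varphi$. Two such functors are isomorphic if and only if the pairs are conjugate. By Lemma \ref{phi}(i), $Z_P(T)$ is the module of $G$-invariant $W$-valued functions on these pairs. The fixed points in the fibre of $m$ over $(\varphi,x)$ are the pairs $(y,z)\in C_\varphi\times C_\varphi$ with $yz=x$. Hence Lemmas \ref{loop} and \ref{phi} give
$$
\delta(\varphi,x)=\sum_{\substack{y,z\in C_\varphi\\ yz=x}}(\varphi,y)\ox(\varphi,z).
$$
So sending a function $\xi$ to the family of elements $\sum_x\xi(\varphi,x)x$ is an isomorphism of algebras
$$
Z_P(T)\cong\prod_\varphi Z(WC_\varphi).
$$

Since $\Phi_P(\Ss)=W$, the map $\Phi_P(\beta)$ is an element of $Z_P(T)$. It is idempotent, because $(\beta\ox\beta)\delta=\beta$. The endomorphism $(\beta\ox1)\delta$ of $T$ acts on $Z_P(T)$ as multiplication by it. Thus the projection $T\to T_b$ identifies $Z_P(T_b)$ with the direct factor $\Phi_P(\beta)Z_P(T)$.

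It remains to compute this idempotent modulo $p$. By Theorem \ref{segal} the composite of $(\varphi,x):\Ss[BP]\to T$ with $\beta$ has the form $\sum_Qa_Q\,\mathrm{tr}_Q^P(1)$ with $a_Q\in W$. The value of $\Phi_P(\beta)$ at $(\varphi,x)$ is $a_P$. Restricting to the base point of $BP$ we find
$$
b(x)=\sum_Qa_Q\,|P:Q|\equiv a_P\pmod p .
$$
Hence the $\varphi$-component of $\Phi_P(\beta)$ is a central idempotent which reduces to $\Br_{\varphi P}(b)$. So it equals $b_\varphi$.
\end{proof}

It follows that the primitive idempotents of $\bar Z_P(T_b)$ are indexed by the conjugacy classes $[\varphi,e]$, where $\varphi:P\to G$ and $(\varphi P,e)$ is a $b$-Brauer pair. As a linear form on $\Phi_P(T)$, the idempotent $[\varphi,e]$ takes the value $e(x)$ at $(\varphi,x)$, and it vanishes at $(\psi,x)$ if $\psi$ is not conjugate to $\varphi$.

We let $E_b(P)$ be the set of those $[\varphi,e]$ for which $\varphi$ is injective. It is nonempty if and only if $P$ embeds in a defect group of $b$. An injective homomorphism $\alpha:Q\to P$ induces a map
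$$
\alpha^*:E_b(P)\to E_b(Q),\qquad[\varphi,e]\mapsto[\varphi\alpha,e_{\varphi\alpha Q}],
$$
where $(\varphi\alpha Q,e_{\varphi\alpha Q})\le(\varphi P,e)$. One has $(\alpha\alpha')^*=\alpha'^*\alpha^*$.

\subsection{Recovering the order of Brauer pairs}

We now describe the sets $E_b(P)$ and the maps $\alpha^*$ in terms of $(T_b,\delta)$ alone. All operations used below are natural in the $\Ss$-module. They therefore respect the summand $T_b$ of $T$ and can be computed on the basis elements $(\varphi,x)$.

A surjection $q:P\to\bar P$ induces a natural map $\Phi_{\bar P}(X)\to\Phi_P(X)$. Indeed, the pullback along $q$ of a transfer from a proper subgroup is a transfer from its preimage. For $X=T$ this map sends $(\varphi,x)$ to $(\varphi q,x)$. If $q$ is an isomorphism, then the resulting bijection of idempotents is $q^*$. We let
$$
I_P(X)\subset\Phi_P(X)
$$
be the sum of the images of these maps over all surjections with nontrivial kernel.

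\begin{Le}\label{injective}
The annihilator of $I_P(T_b)$ in $\bar Z_P(T_b)$ is the product of the factors indexed by the injective homomorphisms $\varphi$. In particular $E_b(P)$ is the set of primitive idempotents which vanish on $I_P(T_b)$.
\end{Le}

\begin{proof}
The submodule $I_P(T)$ is spanned by the basis elements $(\varphi,x)$ for which $\varphi$ is not injective.
\end{proof}

Next let $\iota:Q\to P$ be the inclusion of a subgroup of index $p$. Then $Q$ is normal, and $P$ acts on $\Phi_Q(X)$ through the automorphisms of $Q$ given by conjugation.

\begin{Le}\label{restriction}
Let $\varepsilon\in E_b(Q)$ and $\eta\in E_b(P)$.
\begin{enumerate}
\item[(i)] If $\varepsilon$ is $P$-invariant, then $f\mapsto\varepsilon(f|_{BQ})$ defines an element $\tilde\varepsilon\in\bar Z_P(T_b)$.
\item[(ii)] One has $\varepsilon=\iota^*\eta$ if and only if $\varepsilon$ is $P$-invariant and $\tilde\varepsilon\eta=\eta$.
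\end{enumerate}
\end{Le}

\begin{proof}
(i) We must show that the form vanishes on the transfers from each maximal subgroup $Q'$ of $P$. We use the double coset formula. If $Q'\ne Q$, then $\mathrm{tr}_{Q'}^P(f)$ restricts to a transfer from the proper subgroup $Q\cap Q'$ of $Q$, and this is zero in $\Phi_Q$. If $Q'=Q$, then it restricts to the sum of the $p$ conjugates of $f$. On this sum $\varepsilon$ takes the value $p\,\varepsilon(f)=0$.

(ii) Write $\eta=[\varphi,e]$. Suppose first that $\varepsilon$ is not of the form $[\varphi\iota,e_1]$. Then $\varepsilon\ne\iota^*\eta$. If $\tilde\varepsilon$ is defined, then $\tilde\varepsilon(\varphi,x)=\varepsilon(\varphi\iota,x)=0$ for all $x$, so that $\tilde\varepsilon\eta=0$. Thus both conditions fail.

Now let $\varepsilon=[\varphi\iota,e_1]$. The block $e_1$ is determined by $\varepsilon$, because $C_{\varphi\iota}$ fixes its own blocks. If $c_g$ denotes conjugation of $Q$ by $g\in P$, then
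$$
c_g^*\varepsilon=[\varphi\iota c_g,e_1]=[\varphi\iota,{}^{\varphi(g)^{-1}}e_1].
$$
So $\varepsilon$ is $P$-invariant if and only if $e_1$ is $\varphi P$-stable. In that case $\tilde\varepsilon(\varphi,x)=e_1(x)$ for $x\in C_\varphi$, which says that the $\varphi$-component of $\tilde\varepsilon$ is $\Br_{\varphi P}(e_1)$. Hence $\tilde\varepsilon\eta=\eta$ means $\Br_{\varphi P}(e_1)e=e$. By \eqref{normal} the two conditions together are equivalent to $(\varphi Q,e_1)\le(\varphi P,e)$.
\end{proof}

\begin{Pro}\label{recover}
Let $f:T_b\to T_c$ be a map such that $\bar Z_P(f)$ is an isomorphism of algebras for every finite $p$-group $P$. Let $(D,e_D)$ be a maximal $b$-Brauer pair. Then there are a maximal $c$-Brauer pair $(D',e'_{D'})$ and an isomorphism $\theta:D\to D'$ which carries $\F_b$ onto $\F_c$. Moreover, for each $Q\le D$ the map $\bar Z_Q(f)$ sends $[\theta|_Q,e'_{\theta Q}]$ to $[\mathrm{incl},e_Q]$.
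\end{Pro}

\begin{proof}
By Lemma \ref{injective} the maps $\bar Z_P(f)$ restrict to bijections $E_c(P)\to E_b(P)$. They commute with $\alpha^*$ when $\alpha$ is an isomorphism, by naturality. They also do so when $\alpha$ is an inclusion of index $p$, by Lemma \ref{restriction}. Every injective homomorphism of finite $p$-groups is a composite of maps of these two kinds. So the bijections commute with all the maps $\alpha^*$.

Put $\eta=[\mathrm{incl},e_D]\in E_b(D)$, and let $\eta'=[\theta,e'_{D'}]\in E_c(D)$ correspond to it, where $D'=\theta D$. If $|P|>|D|$, then $E_b(P)$ is empty, hence so is $E_c(P)$. Therefore $(D',e'_{D'})$ is a maximal $c$-Brauer pair.

Let $\iota:Q\to D$ be the inclusion of a subgroup, and let $\alpha:Q\to D$ be injective. Then $\iota^*\eta=[\mathrm{incl},e_Q]$ and $\alpha^*\eta=[\alpha,e_{\alpha Q}]$. By the description of the fusion system in Section \ref{pairs},
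$$
\alpha\in\F_b\iff\alpha^*\eta=\iota^*\eta .
$$
In the same way
$$
\theta\alpha\theta^{-1}\in\F_c\iff\alpha^*\eta'=\iota^*\eta' .
$$
The two right hand sides are equivalent, so $\theta$ carries $\F_b$ onto $\F_c$. The last assertion says that $\iota^*\eta'$ corresponds to $\iota^*\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{precise}(a)}\label{proofa}

By Lemma \ref{invariance} there is an equivalence $f:T_b\to T_c$ which commutes with the coproducts. Hence all the maps $Z_P(f)$ and $\bar Z_P(f)$ are isomorphisms of algebras, and Proposition \ref{recover} provides $\theta$. Idempotents of the commutative algebra $\bar Z_Q(T_b)$ lift uniquely to $Z_Q(T_b)$, and likewise for $c$. So $Z_Q(f)$ maps the direct factor belonging to $[\theta|_Q,e'_{\theta Q}]$ onto the one belonging to $[\mathrm{incl},e_Q]$. By Proposition \ref{centres} these factors are the two centres in the theorem. \qed

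\subsection{Proof of Theorem \ref{precise}(b)}\label{proofb}

Let $\A_d$ be the class of retracts of finite sums of modules $\Ss[BQ]$, where $Q$ is a $p$-group of order at most $p^d$. The tensor product of two objects of $\A_d$ lies in $\A_{2d}$.

\begin{Le}\label{summand}
If $b$ has a defect group $D$ of order at most $p^d$, then $T_b\in\A_d$.
\end{Le}

\begin{proof}
With the conjugation action, $X=A_b^\vee$ is a permutation object. Since $b=\Tr_D^G(a)$, the identity of the conjugation module $WGb$ is the relative trace of multiplication by $a$. By Higman's criterion $WGb$ is relatively $D$-projective, and hence so is its dual $\pi_0X$. Thus the canonical map $\Ind_D^GX\to X$ has a section on $\pi_0$. By Lemma \ref{perm} the section lifts to a map $X\to\Ind_D^GX$ whose composite with the canonical map is an equivalence.

By \eqref{orbits} it follows that $T_b$ is a retract of $X_{hD}$. This is a retract of $\Ss[G\mm D]$, which is a finite sum of modules $\Ss[BC_D(x)]$.
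\end{proof}

\begin{Le}\label{finite}
There are integers $n\le N$, depending only on $p$ and $d$, such that the following holds for all $X,Y\in\A_{2d}$.
\begin{enumerate}
\item[(i)] The kernel of $[X,Y]\to[X,\tau_{\le n}Y]$ is contained in $p[X,Y]$.
\item[(ii)] The groups $[X,Y]$ and $[X,\tau_{\le N}Y]$ have the same image in $[X,\tau_{\le n}Y]$.
\end{enumerate}
\end{Le}

\begin{proof}
Both properties pass to finite sums and retracts. So it suffices to treat the finitely many pairs $X=\Ss[BQ]$, $Y=\Ss[BQ']$ with $|Q|,|Q'|\le p^{2d}$. The groups in question are obtained from those for $k=\mathbb F_p$ by tensoring with $W$, so the choice of $k$ plays no role.

Put $M=[X,Y]$ and $M_j=[X,\tau_{\le j}Y]$. One has $\pi_0Y=W$, and the higher homotopy groups of $Y$ are finite. Hence $M_0=W$, the kernel of $M_j\to M_0$ is finite, and $[\Sigma X,\tau_{\le j}Y]$ is finite. In particular $M=\lim M_j$. The map $M\to M_0$ is onto, as one sees from the trivial homomorphism $Q\to Q'$.

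By Theorem \ref{segal} the $W$-module $M$ is finitely generated, hence compact, and $pM$ is open in it. The kernels of the maps $M\to M_j$ form a decreasing sequence of closed submodules with zero intersection. So they lie in $pM$ for all large $j$, and we can choose $n$ such that (i) holds for all pairs.

For $j\ge n$ the images of $M_j\to M_n$ decrease. They contain the image of $M$, which has finite index in $M_n$, so they become constant. An element of the final image has a finite nonempty set of preimages in each $M_j$. It therefore lifts to $M=\lim M_j$. This gives (ii) for all large $N$.
\end{proof}

Take $n$ and $N$ as in Lemma \ref{finite} and put $R=\Ss_N$. Assume that $R[G]b$ and $R[H]c$ are Morita equivalent. By Lemma \ref{invariance} there is an equivalence
$$
u:R\ox T_b\to R\ox T_c
$$
which commutes with the coproducts. For a connective $\Ss$-module $Y$ the map $Y\to R\ox Y$ is an equivalence on $\tau_{\le N}$. So $u$ induces an equivalence $\tau_{\le N}T_b\to\tau_{\le N}T_c$. By Lemmas \ref{summand} and \ref{finite}(ii) there are maps $f:T_b\to T_c$ and $g:T_c\to T_b$ with
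$$
\tau_{\le n}f=\tau_{\le n}u,\qquad\tau_{\le n}g=\tau_{\le n}u^{-1}.
$$

The $n$-truncation of a tensor product of connective modules depends functorially only on the $n$-truncations of the factors. For connective $R$-modules it is the same over $\Ss$ as over $R$, since $n\le N$. Consequently the maps
$$
gf-1,\qquad fg-1,\qquad\delta f-(f\ox f)\delta
$$
vanish after $n$-truncation. Their sources and targets lie in $\A_{2d}$, so they are divisible by $p$ by Lemma \ref{finite}(i). Since $\Phi_P$ is additive, $\bar Z_P(f)$ is bijective and multiplicative for every $P$. Propositions \ref{recover} and \ref{centres} now give the result. \qed

\section{Applications}

\subsection{Derived equivalences of ordinary blocks}\label{derived}

Let $M$ be a two-sided tilting complex of $WGb$-$WHc$-bimodules. Let $R$ be $\Ss$ or one of its Postnikov sections. We say that $M$ \emph{lifts to $R$} if $M\simeq W\ox_R\tilde M$ for some bounded below $R[G]b$-$R[H]c$-bimodule $\tilde M$.

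\begin{Co}\label{lift}
Let $b$ and $c$ have defect groups of order at most $p^d$. If some two-sided tilting complex between $WGb$ and $WHc$ lifts to $\Ss_{N(p,d)}$, then $b$ and $c$ have isomorphic defect groups and fusion systems.
\end{Co}

\begin{proof}
Put $R=\Ss_{N(p,d)}$, $A=R[G]b$ and $B=R[H]c$. The $A$-module $\tilde M$ is bounded below, and its base change to $\pi_0A=W\ox_RA$ is perfect. Hence $\tilde M$ is perfect over $A$, see \cite[Section 2.7.3]{SAG}. Its $A$-dual $\tilde M^*$ is therefore bounded below and compatible with base change. The canonical maps
$$
\tilde M\ox_B\tilde M^*\to A,\qquad B\to\tilde M^*\ox_A\tilde M
$$
become equivalences after applying $W\ox_R-$. Their cofibres are bounded below, and this functor preserves the lowest nonzero homotopy group. So both maps are equivalences. Thus $A$ and $B$ are Morita equivalent, and Theorem \ref{precise}(b) applies.
\end{proof}

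\begin{Exm}
Let $X$ be any space with commuting left and right actions of $G$ and $H$. The complex $b\,C_*(X;W)\,c$ lifts to $\Ss$, a lift being the corresponding summand of the free $\Ss$-module on $X$. So if this complex induces a derived equivalence, then $b$ and $c$ have isomorphic defect groups and fusion systems. The space need not be finite dimensional, and nothing is assumed about its fixed points.
\end{Exm}

\begin{Exm}
Let $M$ be a Morita bimodule which is a direct summand of a permutation module $W[U]$. The $W$-algebra spanned by the spans of finite $G\times H$-sets from $U$ to $U$ is finite over $W$ and acts on $\Ss[U]$ up to homotopy. By the proof of Lemma \ref{perm} it maps onto $\End_{W[G\times H]}(W[U])$. Hence the idempotent which defines $M$ lifts, and $M$ lifts to $\Ss$. In this case Corollary \ref{lift} gives a new proof of the known theorem that splendid Morita equivalences preserve defect groups and fusion systems \cite{P}.
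\end{Exm}

\subsection{Stable equivalences}

The defect group is determined by less than the Morita class. We say that $A_b$ and $A_c$ are \emph{stably equivalent of Morita type} if there are bimodules $M$ and $M'$ with
$$
M\ox_{A_c}M'\simeq A_b\oplus L,\qquad M'\ox_{A_b}M\simeq A_c\oplus L',
$$
where $L$ and $L'$ are retracts of free bimodules of finite rank.

\begin{Pro}
If $A_b$ and $A_c$ are stably equivalent of Morita type, then $b$ and $c$ have isomorphic defect groups.
\end{Pro}

\begin{proof}
Since $WGb$ is a symmetric algebra, it is self-dual as a conjugation module. By Lemma \ref{perm} and \eqref{orbits} the topological Hochschild homology of $A_b$ over $\Ss$ is therefore
$$
\THH(A_b)\simeq(A_b)_{hG}\simeq T_b .
$$
The module $\THH(A_b;L)$ is a retract of a finite sum of copies of $A_b$, so it is free of finite rank over $\Ss$. The cyclic invariance of $\THH$ now gives $T_b\oplus F\simeq T_c\oplus F'$, with $F$ and $F'$ free of finite rank.

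For $P\ne1$ one has $I_P(\Ss)=\Phi_P(\Ss)$. Hence $\Phi_P/I_P$ takes isomorphic values on $T_b$ and $T_c$. By Lemma \ref{injective} the set $E_b(P)$ is nonempty if and only if $E_c(P)$ is. So each of the two defect groups embeds in the other.
\end{proof}

\subsection{Spectra with a group action}\label{groups}

\begin{The}
Let $G$ and $H$ be finite groups such that the $\infty$-categories of spectra with a $G$-action and of spectra with an $H$-action are equivalent. Then for every prime $p$ the groups $G$ and $H$ have isomorphic Sylow $p$-subgroups and isomorphic $p$-fusion systems, and $BG^\wedge_p\simeq BH^\wedge_p$.
\end{The}

The hypothesis holds in particular if $\Sigma^\infty_+G$ and $\Sigma^\infty_+H$ are equivalent as associative ring spectra. The equivalence is not required to respect the smash product or the trivial representation.

\begin{proof}
An equivalence of presentable stable $\infty$-categories is linear over the sphere spectrum. After base change, $\Ss[G]$ and $\Ss[H]$ are Morita equivalent. The category of $A_b$-modules is not a nontrivial product, because a product decomposition would give a nontrivial central idempotent in $\pi_0A_b=WGb$. So the equivalence matches the blocks of $G$ with those of $H$.

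Let $S$ and $S'$ be Sylow $p$-subgroups of $G$ and $H$, with fusion systems $\F_S(G)$ and $\F_{S'}(H)$. Let $c$ be the block of $H$ which corresponds to the principal block of $G$. By Theorem \ref{precise} we have $\F_S(G)\cong\F_c$. After conjugation $\F_c$ is a subsystem of $\F_{S'}(H)$ on a subgroup of $S'$. By symmetry $\F_{S'}(H)$ is isomorphic to a subsystem of $\F_S(G)$. Comparing the orders of the groups and the numbers of morphisms we find $\F_c=\F_{S'}(H)$.

The last assertion follows from the Martino--Priddy conjecture, proved by Oliver \cite{O1,O2}, according to which finite groups with isomorphic $p$-fusion systems have equivalent $p$-completed classifying spaces.
\end{proof}

\end{document}
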